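# Differentiable taut foliations in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rational homology 3-sphere with a taut foliation also has one whose tangent plane field is of class $C^r$, for any given $r<2$. More generally, on a closed oriented 3-manifold, every cooriented $C^0$-foliation without invariant transverse measure is a limit of such foliations.

The first part of the proof adapts Massoni's construction of foliations as invariant limits of nonintegrable plane fields. We design a dynamical system for which this limit is differentiable. The second part moves all the curvature of a smooth approximation into the domain of that system.

> *A trouble shared is a trouble halved.* (English proverb)

## 1. Introduction

We work on a smooth 3-manifold $M$ which is closed, connected and oriented. Foliations are two-dimensional and cooriented.

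Our main result is that the existence of a taut foliation does not depend on the regularity required of it, as long as this regularity stays below $C^2$.

**Main Theorem.** *Assume that $M$ is a rational homology sphere or, more generally, contains no nonseparating incompressible torus. If $M$ carries a taut foliation, then for every $r<2$ it carries a taut foliation whose tangent plane field is of class $C^r$.*

In particular, the foliation can be taken to be uniquely integrable, with $C^1$ holonomy. So the taut foliations in the $L$-space conjecture may be required to be differentiable without changing the conjecture.

### 1.1 Overview and motivations

#### 1.1.1 Regularity of taut foliations

A **$C^0$-foliation** is a topological foliation whose leaves are $C^1$ and tangent to a continuous plane field. It is **taut** if a closed transversal passes through every point. Every topological foliation is isotopic to a $C^0$-foliation [Cal01], and the usual definitions of tautness agree up to isotopy [CKR19].

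Regularity along the leaves is free of charge: a $C^0$-foliation is isotopic to one with smooth leaves and nearby tangent planes [KR19, Theorem 4.1]. Transverse regularity is a different matter. Brittenham, Naimi and Roberts [BNR97] found graph manifolds which have taut $C^0$-foliations but no taut $C^2$ foliation.

When $b_1(M)>0$, Gabai [Gab83] constructs taut foliations which are smooth away from torus leaves. On rational homology spheres, the general constructions use branched surfaces [Li02] or contact pairs [Mas24, MZ26], and they only provide $C^0$-foliations. For this reason the Eliashberg–Thurston theorem [ET98] had to be extended to the $C^0$ setting, by Bowden [Bow16] and by Kazez and Roberts [KR17].

Several smoothing results are known.

- One-dimensional dynamics can be made Lipschitz by a change of coordinates [DKN07].
- Measured foliations can be smoothed [KR19].
- The weak foliations of a three-dimensional Anosov flow are $C^1$ [HPS77]. They are $C^r$ for all $r<2$ if the flow preserves a volume [HK90].

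To our knowledge, it was not known whether a rational homology sphere with a taut foliation must have one of class $C^1$.

#### 1.1.2 Foliations as invariant plane fields

Building on work of Colin and Firmo [CF11], Massoni [Mas24] constructs foliations from positive contact pairs $(\xi_-,\xi_+)$. His key step is to push both plane fields along a vector field $X\in\xi_-\cap\xi_+$. They rotate towards each other and converge to an invariant plane field $\eta_u$, whose slope is the unique bounded solution of an equation along the orbits of $X$. In this way the curvature is carried off to infinity. In general $\eta_u$ is only continuous. When the pair is Liouville, $X$ expands $\eta_u/X$ [Mas24, §5.1].

We use this mechanism as a smoothing device. If the flow stretches the leaves, it dilutes the curvature as it carries it. If the dilution is fast compared with the transverse contraction, the limit is differentiable, as in the section theorem of [HPS77]. Rather than start from a given pair, we build such a dynamical system inside the foliation. Its return map is a baker's transformation, and its invariant line field plays the role of $\eta_u$.

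### 1.2 Statement of results

The Main Theorem follows from an approximation theorem.

**Theorem A.** *Let $\mathcal F$ be a $C^0$-foliation on $M$ without nontrivial invariant transverse measure, and let $1<r<2$. Then $T\mathcal F$ is a uniform limit of integrable plane fields of class $C^r$.*

The approximating foliations are therefore transverse to any vector field transverse to $\mathcal F$. We do not claim that they are isotopic to $\mathcal F$. Theorem A also improves the regularity of Massoni's construction.

**Corollary B.** *Let $(\xi_-,\xi_+)$ be a taut contact pair on a rational homology sphere, and let $1<r<2$. Its unstable plane field $\eta_u$ is a uniform limit of $C^r$ plane fields tangent to taut foliations.*

The analytic content of Theorem A is an equation between interval diffeomorphisms. For a compact interval $J$, let $\mathrm{Diff}^r_c(J)$ be the group of $C^r$ diffeomorphisms equal to the identity near $\partial J$. If $\psi$ is an embedding defined on the support of $u$, we write $\psi_*u$ for $\psi u\psi^{-1}$, extended by the identity.

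**Theorem C.** *Let $\psi_1,\psi_2:J\to\operatorname{int}J$ be increasing smooth embeddings with disjoint images, let $f,f'\in\mathrm{Diff}^\infty_c(J)$, and let $1<r<2$. There exist $u_1,u_2\in\mathrm{Diff}^r_c(J)$ such that*
$$u_2u_1=f'\,(\psi_{1*}u_1)\,(\psi_{2*}u_2)\,f.$$

To prove Theorem A, we approximate $\mathcal F$ by smooth foliations defined outside one small hole for each minimal set. The obstruction to filling a hole is its monodromy. Theorem C tells us how to cancel the monodromy by shearing along two bands which leave the hole and return to it.

Several ingredients are classical. Concentrating curvature in holes goes back to Thurston [Thu76], and transporting it along leafwise paths to Eliashberg and Thurston [ET98]. Splitting a diffeomorphism into smaller pieces in low regularity is an idea of Pixton [Pix77], Mather [Mat75] and Tsuboi [Tsu89].

### 1.3 Discussion and further directions

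The proof of Theorem C needs constants $\lambda<1/2<\mu$ with $\mu<\lambda^{r-1}$. These exist exactly when $r<2$. This is also the critical exponent in Mather's work on the perfectness of diffeomorphism groups in dimension one.

We do not treat foliations with invariant transverse measures. The Main Theorem therefore leaves the following case open.

**Question.** Does every irreducible $M$ with a nonseparating torus carry a taut foliation of class $C^1$?

# Part I. From invariant line fields to foliations

This part proves the results of the introduction. Two soft statements, Lemma 3.2 and Technical Theorem 3.3, are proved in Part II.

## 2. Invariant line fields

### 2.1 The setup

Write $r=1+\theta$ with $0<\theta<1$. Fix constants $\lambda,\mu,a>0$ such that
$$\lambda<\tfrac12<\mu,\qquad \mu\lambda^{-\theta}<1,\qquad \mu(1-2a)>\tfrac12 .$$
For $i=1,2$, choose a smooth nondecreasing surjection $\chi_i:[0,1]\to[\frac{i-1}2,\frac i2]$ which is constant on $[0,a]$ and on $[1-a,1]$, with $\chi_i'\le\mu$. Let $A_1,A_2$ be affine maps of $\mathbb R$ of slope $\lambda$ such that $A_1[0,1]$ and $A_2[0,1]$ are disjoint subintervals of $(0,1)$.

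We consider line fields $dz/dy=k(y,z)$ on $[0,1]\times\mathbb R$, where $k$ vanishes for $z\notin[0,1]$. When $k$ is continuous and Lipschitz in $z$, we denote its flow from $y_0$ to $y_1$ by $H_k[y_0,y_1]$. Define
$$(\mathcal Lk)(y,z)=\sum_{i=1}^2\lambda\,\chi_i'(y)\,k\big(\chi_i(y),A_i^{-1}z\big).$$
This operator cuts the square into two halves, stretches them horizontally, and stacks them. The $i$-th term is supported in the strip $z\in A_i[0,1]$. If $w$ solves $w'=k(y,w)$, then $A_i\circ w\circ\chi_i$ solves the equation of $\mathcal Lk$ in that strip. Hence
$$H_{\mathcal Lk}[a,1-a]=\big(A_{1*}H_k[0,\tfrac12]\big)\big(A_{2*}H_k[\tfrac12,1]\big).\tag{2.1}$$

**Proposition 2.1.** *Let $k_0$ be smooth. The equation $k=k_0+\mathcal Lk$ has a unique bounded solution. It is continuous, and $\partial_zk$ is continuous and uniformly $\theta$-Hölder in $z$.*

*Proof.* The two terms of $\mathcal L$ have disjoint supports, so
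$$\|\partial_z^j\mathcal Lk\|_\infty\le\mu\lambda^{1-j}\|\partial_z^jk\|_\infty,\qquad j=0,1,2,$$
whenever the right-hand side is defined. The case $j=0$ gives existence and uniqueness, with $k=\sum_{n\ge0}\mathcal L^nk_0$.

The cases $j=1,2$ give $\|\partial_z\mathcal L^nk_0\|_\infty\le C\mu^n$ and $\|\partial^2_z\mathcal L^nk_0\|_\infty\le C(\mu/\lambda)^n$. The $\theta$-Hölder seminorm of a function $g$ of $z$ is at most $2\|g\|_\infty^{1-\theta}\|g'\|_\infty^\theta$. So the seminorm of $\partial_z\mathcal L^nk_0$ is at most $2C(\mu\lambda^{-\theta})^n$, which is summable. ∎

**Remark 2.2.** This is a discrete-time version of [Mas24, §2]. The map $k\mapsto k_0+\mathcal Lk$ preserves order. For large $c$, it turns the line fields of slopes $\pm c$ on the square strictly towards each other, and their iterates converge monotonically to $k$. They correspond to $\xi_\pm$, and $k$ corresponds to $\eta_u$. The inequality $\mu<1$ corresponds to the Liouville condition.

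### 2.2 Proof of Theorem C

Choose a smooth coordinate on $J$ with the following properties:

- $[0,1]\subset\operatorname{int}J$;
- the supports of $f,f'$ and the intervals $\psi_i(J)$ lie in $(0,1)$;
- each $\psi_i(J)$ has length greater than $\lambda$.

This is possible since $2\lambda<1$. Next choose $v_i\in\mathrm{Diff}_c^\infty(\psi_i(J))$ such that $v_i\psi_i$ agrees on $[0,1]$ with an affine map $A_i$ of slope $\lambda$. Put $v=v_1v_2$. For $u_1,u_2$ supported in $[0,1]$, the equation becomes
$$u_2u_1=(f'v^{-1})\,(A_{1*}u_1)(A_{2*}u_2)\,(vf).\tag{2.2}$$

The diffeomorphisms $vf$ and $f'v^{-1}$ are smooth and supported in $(0,1)$. We can therefore choose a smooth $k_0$, vanishing for $y\in[a,1-a]$, such that
$$H_{k_0}[0,a]=vf,\qquad H_{k_0}[1-a,1]=f'v^{-1}.$$
Let $k$ be given by Proposition 2.1, and set $u_1=H_k[0,\frac12]$ and $u_2=H_k[\frac12,1]$. These are supported in $[0,1]$. They are of class $C^{1+\theta}$, because the logarithmic derivative of the flow is the integral of $\partial_zk$ along trajectories.

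We have $k=\mathcal Lk$ for $y\in[a,1-a]$, and $k=k_0$ elsewhere. Computing $u_2u_1=H_k[0,1]$ over the three intervals, and using (2.1), gives (2.2). ∎

## 3. Foliations with holes

In Sections 3 to 6, $\mathcal F$ is a $C^0$-foliation with smooth leaves, and $\upsilon$ is a smooth vector field positively transverse to it. *Vertical* means tangent to $\upsilon$. A **vertical arc** is a compact embedded orbit segment.

### 3.1 Columns and convergence

A **column** is a compact set of the form
$$C=\{(x,F(x,t)) : x\in D,\ t\in I\}$$
in smooth local coordinates $(x,z)\in\mathbb R^2\times\mathbb R$ with $\upsilon=\partial_z$. Here $D$ is a disc, possibly with corners, $I$ is a compact interval, and the graphs $z=F(x,t)$ are plaques of $\mathcal F$.

We write $C=D\times I$ and call $t$ the **level**. We normalize it so that $F(x_0,\cdot)$ is increasing and affine at a base point $x_0\in\partial D$. The maps $F$ and $d_xF$ are continuous, and they extend to a neighborhood of $D\times I$.

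For $1<r\le\infty$, a foliation is of **class $C^{\infty,r}$** if it is locally given by a family of graphs $z=G(x,t)$ such that $\partial_tG>0$, and $G$ and all its $x$-derivatives are $C^r$. Its tangent plane field is then $C^r$.

We write $G_n\to F$ if $G_n$ and $d_xG_n$ converge uniformly to $F$ and $d_xF$. Foliations $\mathcal G_n$ **converge to $\mathcal F$ near** a compact set $S$ if they are defined on a neighborhood of $S$ independent of $n$, and are locally given there by families $G_n\to F$. We freely discard finitely many terms.

Both tangent planes and holonomy maps then converge. If $D\times I\subset S$, then $\mathcal G_n$ is given over $D$ by a single family $G_n\to F$. At any one point $x_1$, we may prescribe $G_n(x_1,\cdot)$ to be any sequence of $C^r$ parametrizations converging to $F(x_1,\cdot)$.

We will often use the following observation. If $\chi=\chi(x)$ is a fixed smooth function with values in $[0,1]$, then
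$$G_n\to F\ \text{ and }\ G'_n\to F\quad\Longrightarrow\quad(1-\chi)G_n+\chi G_n'\to F,\tag{3.1}$$
and the interpolated family still has positive $t$-derivative.

### 3.2 Holes and bands

Fix finitely many disjoint columns, called **holes**, and let $\Omega$ be the complement of their interiors. Suppose that $\mathcal G_n$ converges to $\mathcal F$ near $\Omega$.

Let $E=D\times I$ be a hole. The **monodromy** of $E$ is the holonomy of $\mathcal G_n$ once around $\partial D\times I$, based at $x_0$. It converges to the identity. Since $\mathcal G_n$ is defined near the top and bottom faces of $E$, the monodromy is supported in a fixed compact subinterval of $\operatorname{int}I$.

We cut the cylinder $\partial D\times I$ along the vertical arc over $x_0$. Each curve traced by $\mathcal G_n$ on the cut cylinder is **labeled** by its initial level. As $n\to\infty$, labels converge to levels.

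A **band** is a column $B\subset\Omega$ over a rectangle $[0,1]\times[-1,1]$ which meets the holes exactly along its *initial* and *terminal* ends, the faces over $\{0\}\times[-1,1]$ and $\{1\}\times[-1,1]$. We require the ends to lie in the interiors of the cut cylinders. The holonomy of $\mathcal G_n$ along $B$ sends labels at the initial end to labels at the terminal end. We denote it by $h_n$.

**Lemma 3.1 (Shearing).** *Assume that the $\mathcal G_n$ are smooth. Let $u_n$ be $C^r$ diffeomorphisms converging uniformly to the identity, supported in a fixed compact interval interior to the levels of the initial end of $B$. Then there are foliations $\mathcal G'_n$ of class $C^{\infty,r}$, converging to $\mathcal F$ near $\Omega$ and equal to $\mathcal G_n$ on $\Omega\setminus B$, with the following property. A leaf of $\mathcal G_n'$ running positively around a hole changes its label by $u_n^{-1}$ when it crosses the initial end, and by $h_{n*}u_n$ when it crosses the terminal end.*

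*Proof.* Near $B$, describe $\mathcal G_n$ by a family $G_n(x,t)$, where $t$ is the label at the initial end. Let $y\in[-1,1]$ be the coordinate across the band, oriented so that the terminal end is crossed with $y$ increasing. Since the leaves are oriented, the initial end is crossed with $y$ decreasing.

Choose a cutoff $\chi(y)$ equal to $0$ near $-1$ and to $1$ near $1$, and use the family
$$(1-\chi(y))\,G_n(x,t)+\chi(y)\,G_n(x,u_n(t)).$$
It defines the original foliation near $y=\pm1$ and near the top and bottom faces of $B$. Crossing the band with $y$ increasing applies $u_n$. Convergence follows from (3.1). ∎

We may shear along several disjoint bands at once. The new monodromy of a hole is then obtained by applying the factors of Lemma 3.1 in the order in which the ends are crossed, followed by the old monodromy.

### 3.3 Extension and concentration

**Lemma 3.2 (Extension).** *Let $C=D\times I$ be a column, and let $Z\subset\partial D$ be either $\partial D$ or a finite, possibly empty, union of disjoint arcs. Let $\mathcal G_n$ be foliations of class $C^{\infty,r}$ converging to $\mathcal F$ near $S=(D\times\partial I)\cup(Z\times I)$.*

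1. *If $Z\neq\partial D$, or if the monodromies around $C$ are trivial, then the sequence extends to one converging to $\mathcal F$ near $C$.*
2. *If $Z=\partial D$, there is a compact interval $I'\subset\operatorname{int}I$ such that, for every disc $D'\subset\operatorname{int}D$, the sequence extends to one converging to $\mathcal F$ near $C\setminus\operatorname{int}(D'\times I')$.*

*The extensions are of class $C^{\infty,r}$ and agree with $\mathcal G_n$ on a fixed neighborhood of $S$.*

**Technical Theorem 3.3.** *Let $E_1,\dots,E_p$ be disjoint columns such that every leaf of $\mathcal F$ meets the interior of one of them. There is a sequence of smooth foliations converging to $\mathcal F$ near $M\setminus\bigcup_i\operatorname{int}E_i$.*

## 4. Constructing differentiable foliations

### 4.1 Spiraling bands

Assume that $\mathcal F$ has no nontrivial invariant transverse measure.

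**Lemma 4.1.** *Let $K$ be a minimal set of $\mathcal F$. Any neighborhood of $K$ contains a column $E=D\times I$ and two disjoint bands $B_\gamma,B_\delta$ from $E$ to itself with the following properties, up to reversing the direction of $\upsilon$.*

1. *We have $[0,1]\subset\operatorname{int}I$, and the plaques of levels $0$ and $1$ lie in $K$.*
2. *The holonomy $\phi$ of $\mathcal F$ along $B_\gamma$ is defined on a neighborhood of $[0,1]$. It satisfies $\phi(0)=0$ and $\phi(t)<t$ for $0<t\le1$.*
3. *The holonomy $\delta$ of $\mathcal F$ along $B_\delta$ is defined near $0$, and $\delta(0)=1$.*

*Proof.* By Lemma A.1, some leaf of $K$ contains a loop whose holonomy moves points of $K$ arbitrarily close to the base point. The loops without this property form a normal subgroup, and the fundamental group of a surface is normally generated by simple closed curves. So we may take the loop to be a smooth simple closed curve $\gamma_0$.

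Let $\mathcal A_0$ be a thin open vertical annulus with core $\gamma_0$. The leaves of $\mathcal F$ trace a one-dimensional foliation on it. Choose $w\in K\cap\mathcal A_0$ close to $\gamma_0$ and not fixed by the holonomy. In one direction, which we call forward, the trace through $w$ moves towards $\gamma_0$. It therefore spirals onto a closed trace $\gamma\subset K$. Up to reversing $\upsilon$, it does so from above.

Let $\mathcal A\subset\mathcal A_0$ be the compact region swept by the forward traces issuing from the vertical arc between $\gamma$ and $w$. All traces in $\mathcal A\setminus\gamma$ spiral onto $\gamma$.

The leaf $L$ containing $\gamma$ is dense in $K$, so it meets the interior of $\mathcal A$ in $\mathcal A_0$. Choose a smooth embedded path in $L$ from $\gamma$ to $\mathcal A\setminus\gamma$, transverse to $\mathcal A_0$. Passing to a subpath, we may assume that it meets $\mathcal A$ only at its endpoints. Let $q$ be its terminal point, and let $o\in\gamma$ be the point below $q$. After modifying the path in a thin collar of $\gamma$ in $L$, we may assume that it starts at $o$.

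Let $E$ be a column around a slight extension of the vertical arc $[o,q]$, so thin that the path meets it only in two end segments. Give $o$ and $q$ the levels $0$ and $1$. Sliding $[o,q]$ once forward around $\gamma$ sweeps a subset of $\mathcal A$. Let $B_\gamma$ be a slight thickening of the part of this subset outside $E$. Let $B_\delta$ be a slight thickening of the part of the path outside $E$. The two bands are disjoint because the interior of the path misses $\mathcal A$. ∎

The direction of $\upsilon$ plays no role below, so we ignore the possible reversal.

Let $U_K$ be the union of the leaves whose closure contains $K$. A leaf lies in $U_K$ if and only if it meets $E$ at a level in $(0,1)$. Indeed, such a leaf spirals onto $\gamma$, and conversely the level $\phi(1)\in(0,1)$ lies in $K$. Hence $U_K$ is open.

The sets $U_K$ cover $M$, so finitely many of them do. We apply Lemma 4.1 to the corresponding minimal sets, in pairwise disjoint neighborhoods. We obtain finitely many disjoint configurations $(E,B_\gamma,B_\delta)$ such that every leaf accumulates on the level-$1$ plaque of one of them.

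### 4.2 Proof of Theorem A

By [KR19, Theorem 4.1], we may assume that $\mathcal F$ has smooth leaves. We take as holes the columns $E$ just constructed, and let $\Omega$ be the complement of their interiors. The following is done at all of them simultaneously, so we describe only one.

**Step 1: a smooth approximation with small monodromy.** For large $j$, let $J=[1-1/j,1+1/j]$. Then $J$ and $\phi(J)$ are disjoint. So the intervals $\phi^i(J)$, $i\ge0$, are pairwise disjoint and converge to $0$. Their maximal length tends to $0$ as $j\to\infty$, since $\phi^i\to0$ uniformly on a fixed interval $[0,1+\eta]$.

Choose $m=m(j)\geq1$ so large that $\phi^m(J)$ and $\phi^{m+1}(J)$ lie in $(0,1/j)$ and are mapped by $\delta$ into $\operatorname{int}J$.

Fix a disc $D'\subset\operatorname{int}D$. Every leaf meets the interior of one of the columns $D'\times J$, so Technical Theorem 3.3 applies to these columns. For each $j$, we pick a sufficiently late term $\mathcal G_j$ of the resulting sequence. Let $\phi_j$ and $\delta_j$ be its holonomies along the two bands. We can arrange the following.

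- The smooth foliations $\mathcal G_j$ converge to $\mathcal F$ near $\Omega$.
- The monodromy $f$ of $\mathcal G_j$ around $E$ lies in $\mathrm{Diff}^\infty_c(J)$.
- The intervals $J_i=\phi_j^i(J)$, $0\le i\le m+1$, are pairwise disjoint and lie in $(0,1+1/j]$. Their maximal length tends to $0$ as $j\to\infty$.
- The intervals $J_m$ and $J_{m+1}$ lie in $(0,1/j)$, and the maps
$$\psi_1=\delta_j\phi_j^m,\qquad\psi_2=\delta_j\phi_j^{m+1}$$
send $J$ into $\operatorname{int}J$.

The maps $\psi_1,\psi_2$ are increasing smooth embeddings, and their images are disjoint.

**Step 2: canceling the monodromy.** Let $u_1,u_2\in\mathrm{Diff}^r_c(J)$, and let $w$ be one of $u_1u_2$ and $u_2u_1$. These will be chosen shortly. Set
$$U=\Big(\prod_{i=0}^{m-1}(\phi_j^i)_*w\Big)\cdot(\phi_j^m)_*u_2,\qquad V=(\phi_j^m)_*u_1\cdot(\phi_j^{m+1})_*u_2 .$$
Whatever the choices, $U$ and $V$ converge uniformly to the identity as $j\to\infty$, because they are supported in the short intervals $J_i$. We may therefore shear by $U$ along $B_\gamma$ and by $V$ along $B_\delta$, using Lemma 3.1.

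The new monodromy is a product of the five maps
$$f,\qquad U^{-1},\qquad \phi_{j*}U,\qquad V^{-1},\qquad \delta_{j*}V=(\psi_{1*}u_1)(\psi_{2*}u_2).$$
Each of them preserves every $J_i$ and is the identity elsewhere. The order of the factors on each $J_i$ depends only on the positions of the ends of the bands. We examine the intervals in turn.

- On $J_i$ with $1\le i\le m-1$, the only nontrivial factors are $(\phi_j^i)_*w$ and its inverse. They cancel.
- On $J_{m+1}$, the only nontrivial factors are $(\phi_j^{m+1})_*u_2$ and its inverse. They cancel.
- On $J_m$, the factors are the images under $(\phi^m_j)_*$ of $w$, $u_1^{-1}$ and $u_2^{-1}$. Depending on their cyclic order, the product is trivial for $w=u_1u_2$ or for $w=u_2u_1$. We make that choice of $w$.
- On $J_0=J$, the factors are $f$, $w^{-1}$ and $\delta_{j*}V$. Depending on their cyclic order, the product is trivial when
$$w=f\,(\psi_{1*}u_1)(\psi_{2*}u_2)\qquad\text{or when}\qquad w=(\psi_{1*}u_1)(\psi_{2*}u_2)\,f.$$

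In either case, Theorem C provides $u_1,u_2$ solving the last equation. If $w=u_1u_2$, we apply it with the indices exchanged, which is allowed since $\psi_{1*}u_1$ and $\psi_{2*}u_2$ commute.

**Step 3: filling the holes.** We now have foliations of class $C^{\infty,r}$ converging to $\mathcal F$ near $\Omega$, with trivial monodromy around every hole. By Lemma 3.2(1), they extend to foliations of the same class converging to $\mathcal F$ on all of $M$. Their tangent plane fields are $C^r$ and converge uniformly to $T\mathcal F$. ∎

### 4.3 Proof of the Main Theorem and of Corollary B

A $C^0$-foliation is taut if and only if some smooth closed 2-form is positive on its tangent planes [Sul76; Mas24, Appendix B]. In particular, tautness is an open condition on tangent plane fields.

Let $\mathcal F$ be a taut $C^0$-foliation on a rational homology sphere, and let $\omega$ be such a form. An invariant transverse measure would define a closed 2-current, by integration over the leaves. This current would be positive on $\omega$, which is impossible since $\omega$ is exact. So Theorem A applies, and the approximating foliations are eventually taut. This proves the Main Theorem for rational homology spheres.

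It also proves Corollary B, because the unstable plane field of a taut contact pair is a uniform limit of tangent plane fields of taut $C^0$-foliations [Mas24, §4.1].

Suppose finally that $b_1(M)>0$. By the theorems of Novikov and Rosenberg (see [Cal07]), either $M=S^1\times S^2$, which has a smooth taut foliation, or $M$ is irreducible. In the second case, choose an incompressible surface minimizing the Thurston norm in a nonzero class. By hypothesis its torus components are separating, so we may discard them. Gabai's theorem [Gab83, Theorem 5.5] gives a taut foliation containing this surface which is smooth except possibly along its torus components. As there are none, the foliation is smooth. ∎

# Part II. Concentrating the curvature

This part proves Lemma 3.2 and Technical Theorem 3.3. It makes no assumption on invariant measures.

## 5. Extension over a column

We prove Lemma 3.2. Write $I=[0,1]$. Choose $s>0$, a disc $D^+$ containing $D$ in its interior, and a regular neighborhood $N$ of $Z$ in $D^+$, such that $\mathcal G_n$ converges to $\mathcal F$ near
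$$D^+\times\big([-s,s]\cup[1-s,1+s]\big)\qquad\text{and near}\qquad N\times[-s,1+s].$$
On the first set, describe $\mathcal G_n$ by a family $G^0_n\to F$.

**Step 1: a model matching the top and bottom.** Let $F_n$ be a sequence of mollifications of $F$ in all variables. Then $F_n$ is smooth and $F_n\to F$. Moreover $\partial_tF_n>0$, since $F$ is strictly increasing in $t$. Put
$$\widehat F_n(x,t)=F_n\big(x,\,t+\sigma_n(\tfrac12-t)\big).$$
If $\sigma_n>0$ tends to $0$ slowly enough, then $\widehat F_n>G_n^0$ for $t\in[s/2,s]$, and $\widehat F_n<G^0_n$ for $t\in[1-s,1-s/2]$.

Let $\zeta(t)$ be a smooth function which vanishes outside $(s/2,1-s/2)$, equals $1$ on $[s,1-s]$, and is monotone on the two remaining intervals. Set
$$H_n=(1-\zeta)\,G^0_n+\zeta\,\widehat F_n .$$
By the choice of $\sigma_n$, we have $\zeta'\cdot(\widehat F_n-G^0_n)\ge0$. Hence $\partial_tH_n>0$. Also $H_n\to F$, and $H_n=G_n^0$ for $t\notin(s/2,1-s/2)$.

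**Step 2: proof of (1).** Over each component of $N$, the foliation $\mathcal G_n$ is given by a single-valued family $G_n\to F$. This is because the component is a disc, or because the monodromy is trivial. Normalize $G_n$ to agree with $H_n$ at one point of the component.

For $t\notin(s/2,1-s/2)$, the families $G_n$ and $H_n$ describe the same plaques with the same normalization, so they coincide. Let $\chi$ be a cutoff function supported in $N$ and equal to $1$ near $Z$. By (3.1), the family $\chi G_n+(1-\chi)H_n$ gives the required extension.

**Step 3: proof of (2).** Take $I'=[s/4,1-s/4]$. Given $D'$, choose a smaller disc $D''\subset\operatorname{int}D'$, and shrink $N$ so that it misses $D'$. Let $\varsigma$ generate the deck group of the universal cover of the annulus $D^+\setminus\operatorname{int}D''$.

Over the lift of $N$, the foliation $\mathcal G_n$ is given by a family $G_n$, normalized as in Step 2. It satisfies
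$$G_n(\varsigma x,t)=G_n(x,m_n(t)),\tag{5.1}$$
where $m_n\to\mathrm{id}$, and $m_n$ is the identity outside $(s/2,1-s/2)$.

On a fundamental sector of the cover, define
$$H_n'(x,t)=(1-\chi_0(x))\,H_n(x,t)+\chi_0(x)\,H_n(x,m_n(t)).$$
Here the cutoff $\chi_0$ equals $0$ near the first side of the sector and $1$ near the second. Extend $H'_n$ to the whole cover by the rule (5.1).

With $\chi$ as in Step 2, the family $\chi G_n+(1-\chi)H'_n$ also satisfies (5.1). It therefore defines a foliation over $D^+\setminus\operatorname{int}D''$, and these foliations converge to $\mathcal F$ by (3.1). For $t\notin(s/2,1-s/2)$, the family equals $G_n^0$, which is defined over all of $D^+$. So the foliations are defined on a fixed neighborhood of $C\setminus\operatorname{int}(D'\times I')$. ∎

## 6. Proof of the Technical Theorem

### 6.1 A decomposition into columns

We use the standard construction of a branched surface from finitely many plaques; compare [Goo86] and the flow box decompositions of [KR17].

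Choose finitely many disjoint smooth closed discs in leaves, with union $P$, such that $\operatorname{int}P$ meets every orbit segment of a given small length. Call a vertical arc a *fiber* if it meets $\operatorname{int}P$ exactly at its two endpoints.

Put $\partial P$ in general position. Then each fiber contains at most two points of $\partial P$. When it contains two, the corresponding arcs of $\partial P$ have transverse vertical projections. The fibers form a compact branched surface, whose branch locus consists of the fibers meeting $\partial P$.

Choose a fine cell decomposition of this branched surface, with the branch locus in the 1-skeleton and its double points among the vertices. Put a thin column around the fiber over each vertex. Then put a thinner column around what remains of the vertical rectangle over each edge. What remains over each 2-cell is again a column. The top and bottom faces of all these columns lie in $P$.

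Whenever $P$ enters the interior of a vertex or edge column, extend it to a full plaque of that column and cut the column along this plaque. Let $P^+$ be the union of $P$ and these plaques. It is contained in a finite disjoint union of discs in leaves.

List the vertex columns first, then the edge columns, then the face columns. Each column meets the union of $P^+$ and the earlier columns in a set $(D\times\partial I)\cup(Z\times I)$. In the three cases, $Z$ is respectively empty, a pair of arcs, and $\partial D$.

### 6.2 Smoothing outside auxiliary holes

Mollifying $F$ over the discs containing $P^+$ gives smooth foliations converging to $\mathcal F$ near $P^+$. By Lemma 3.2(1), we extend them over the vertex columns and then over the edge columns.

By compactness, there are vertical arcs $J_i\subset\operatorname{int}E_i$ such that every leaf meets the interior of one of them.

For each face column $D\times I$, let $I'$ be the interval given by Lemma 3.2(2). Choose a compact interval $I''$ with $I'\subset\operatorname{int}I''$ and $I''\subset\operatorname{int}I$. Choose a point $x\in\operatorname{int}D$ such that the vertical arc $c=\{x\}\times I''$ misses all the $J_i$.

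Let $q\in\{x\}\times I'$. The finitely many arcs $c$ and $J_i$ meet the leaf of $q$ in a closed discrete subset of that leaf. So this leaf contains a smooth embedded path from $q$ to the interior of some $J_i$, which meets these arcs only at its endpoints.

Sliding a short vertical arc along this path sweeps an embedded vertical rectangle. The rectangle meets the arcs only along its two vertical sides, which lie in $\operatorname{int}c$ and $\operatorname{int}J_i$. For each $c$, we keep finitely many such rectangles, whose initial sides have interiors covering $\{x\}\times I'$.

Now choose thin disjoint columns around the arcs $c$ and $J_i$, and take them as holes. We call them *auxiliary* and *principal* holes, respectively. We take each principal hole inside $E_i$. We take all holes so thin that each rectangle meets them only in two end strips. Outside the holes, each rectangle thickens to a band from an auxiliary hole to a principal one. Different bands may intersect.

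By Lemma 3.2(2), our sequence extends to smooth foliations $\mathcal G_n$ converging to $\mathcal F$ near the complement of the interiors of the holes. The monodromy of each auxiliary hole is supported in the corresponding interval $I'$.

### 6.3 Emptying the auxiliary holes

Fix an auxiliary hole, with monodromy $m_n$. Let $I_1,\dots,I_k$ be the level intervals of the initial ends of its bands. Their interiors cover $I'$. Since $m_n\to\mathrm{id}$ uniformly, the usual fragmentation of interval diffeomorphisms gives
$$m_n=f_{n,1}\cdots f_{n,k}.$$
Here $f_{n,l}$ is smooth, is supported in a fixed compact subinterval of $\operatorname{int}I_l$, and converges uniformly to the identity.

Apply Lemma 3.1 to the $k$-th band, with $u_n=f_{n,k}$. The foliations remain smooth and still converge to $\mathcal F$. The monodromy of our hole becomes $f_{n,1}\cdots f_{n,k-1}$. The other auxiliary holes are unaffected, since the band does not meet them.

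Apply the lemma to the new sequence along the $(k-1)$-st band, and so on. After $k$ steps the monodromy is trivial. We do the same for each auxiliary hole, and then fill all of them by Lemma 3.2(1).

The resulting smooth foliations converge to $\mathcal F$ near the complement of the interiors of the principal holes. This set contains $M\setminus\bigcup_i\operatorname{int}E_i$. ∎

## Appendix A. Holonomy in minimal sets

The following lemma is a version of a classical dichotomy going back to Sacksteder [Sac65]. We include a proof which needs no transverse regularity.

**Lemma A.1.** *Suppose that $\mathcal F$ has no nontrivial invariant transverse measure, and let $K$ be a minimal set. Some leaf of $K$ contains a loop whose holonomy moves points of $K$ arbitrarily close to the base point.*

*Proof.* Fix $p\in K$, and vertical arcs $I_1\supset I_2\supset\cdots$ which contain $p$ in their interiors and shrink to $p$. For a vertical arc $A$, let $N_j(A)\in\mathbb N\cup\{\infty\}$ be the supremum of the number of pairwise disjoint holonomy images of $I_j$ contained in $A$.

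The function $N_j$ is invariant under holonomy, and it vanishes on arcs missing $K$. If $A$ is divided at a point into two arcs $A'$ and $A''$, then
$$N_j(A')+N_j(A'')-1\le N_j(A)\le N_j(A')+N_j(A'')+1.\tag{A.1}$$
By minimality, for each $l$, any vertical arc can be divided into finitely many arcs, each of which either misses $K$ or is sent into $\operatorname{int}I_l$ by a holonomy map. Taking $l=1$, we get
$$N_j(A)\le C_A\,\big(N_j(I_1)+1\big),$$
with $C_A$ independent of $j$.

The set $K$ is not a compact leaf, since a compact leaf carries an invariant measure. So the leaf of $p$ meets $\operatorname{int}I_1$ infinitely often, and $N_j(I_1)\to\infty$.

Suppose that $N_j(I_1)$ is finite for every $j$. Along a nonprincipal ultrafilter, define
$$\nu(A)=\lim_j N_j(A)/N_j(I_1).$$
Then $\nu$ is finite and invariant under holonomy. It is additive under division by (A.1), and $\nu(I_1)=1$. On each vertical arc, $z\mapsto\nu([z_0,z])$ is a nondecreasing function. The associated Stieltjes measures form a nontrivial invariant transverse measure, a contradiction.

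Hence $N_j(I_1)=\infty$ for some $j$. Divide $I_1$ as above, with $l=j$. By (A.1), one of the pieces has $N_j=\infty$. So $\operatorname{int}I_j$ contains two disjoint holonomy images of $I_j$, and one of them misses $p$. We obtain a holonomy map $\psi:I_j\to\operatorname{int}I_j$ with $\psi(p)\ne p$.

The points $\psi^n(p)\in K$ converge monotonically to a fixed point $p_\infty\in K$. The germ of $\psi$ at $p_\infty$ is the holonomy of a loop in the leaf of $p_\infty$, and it moves all the points $\psi^n(p)$. ∎

## References

[Bow16] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).

[BNR97] M. Brittenham, R. Naimi, R. Roberts, *Graph manifolds and taut foliations*, J. Differential Geom. 45 (1997).

[Cal01] D. Calegari, *Leafwise smoothing laminations*, Algebr. Geom. Topol. 1 (2001).

[Cal07] D. Calegari, *Foliations and the geometry of 3-manifolds*, Oxford University Press, 2007.

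[CF11] V. Colin, S. Firmo, *Paires de structures de contact sur les variétés de dimension trois*, Algebr. Geom. Topol. 11 (2011).

[CKR19] V. Colin, W. Kazez, R. Roberts, *Taut foliations*, Comm. Anal. Geom. 27 (2019).

[DKN07] B. Deroin, V. Kleptsyn, A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. 199 (2007).

[ET98] Y. Eliashberg, W. Thurston, *Confoliations*, University Lecture Series 13, Amer. Math. Soc., 1998.

[Gab83] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[Goo86] S. Goodman, *Vector fields with transverse foliations, II*, Ergodic Theory Dynam. Systems 6 (1986).

[HPS77] M. Hirsch, C. Pugh, M. Shub, *Invariant manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[HK90] S. Hurder, A. Katok, *Differentiability, rigidity and Godbillon–Vey classes for Anosov flows*, Publ. Math. IHÉS 72 (1990).

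[KR17] W. Kazez, R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).

[KR19] W. Kazez, R. Roberts, *$C^{1,0}$ foliation theory*, Algebr. Geom. Topol. 19 (2019).

[Li02] T. Li, *Laminar branched surfaces in 3-manifolds*, Geom. Topol. 6 (2002).

[Mas24] T. Massoni, *Taut foliations and contact pairs in dimension three*, arXiv:2405.15635.

[MZ26] T. Massoni, J. Zung, *Ziggurats, taut foliations, and contact structures*, arXiv:2608.30031.

[Mat75] J. Mather, *Commutators of diffeomorphisms, II*, Comment. Math. Helv. 50 (1975).

[Pix77] D. Pixton, *Nonsmoothable, unstable group actions*, Trans. Amer. Math. Soc. 229 (1977).

[Sac65] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[Sul76] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. 36 (1976).

[Thu76] W. Thurston, *Existence of codimension-one foliations*, Ann. of Math. 104 (1976).

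[Tsu89] T. Tsuboi, *On the foliated products of class $C^1$*, Ann. of Math. 130 (1989).
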